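# Null controllability of heat equations with a measurable density, and with a measurable metric in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\rho(x)\partial_ty-\Delta y=f\mathbf 1_\omega$ is null controllable in every dimension, from every open set and in every time, for every bounded measurable density $\rho>0$. The cost depends on $\rho$ only through an upper bound. This settles the multidimensional case of the López–Zuazua problem of uniform null controllability with a rapidly oscillating density. In the plane we also treat all bounded Lipschitz domains, all uniformly elliptic measurable Riemannian metrics, and all densities in $L^p$ with $p>1$. The result fails for $p=1$. The proofs couple a stationary Carleman estimate to the step size of the implicit Euler scheme.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded connected open set, let $\omega\subset\Omega$ be open and nonempty, and let $K\ge1$. Consider
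$$
\rho(x)\,\partial_ty-\operatorname{div}(a(x)\nabla y)=f\mathbf 1_\omega\ \text{ in }(0,T)\times\Omega,\qquad y|_{\partial\Omega}=0,\qquad y(0)=y_0. \tag{1}
$$
Throughout, $\rho>0$ a.e., and $a$ is a real symmetric measurable matrix field with $K^{-1}I\le a\le KI$. We write $\|v\|_\rho^2=\int_\Omega\rho v^2$. Let $A=-\rho^{-1}\operatorname{div}(a\nabla\cdot)$ be the self-adjoint Dirichlet operator on $L^2_\rho=L^2(\Omega,\rho\,dx)$.

By duality, every $y_0\in L^2_\rho$ can be steered to $y(T)=0$ with $\|f\|_{L^2}\le C_T\|y_0\|_\rho$ if and only if
$$
\|e^{-TA}u_0\|_\rho\le C_T\,\|e^{-tA}u_0\|_{L^2((0,T)\times\omega)}\qquad\text{for all }u_0\in L^2_\rho. \tag{2}
$$

### Previous results

**Coefficients.** Inequality (2) is due to Lebeau–Robbiano [LR] and Fursikov–Imanuvilov [FI] for regular coefficients. For $d\ge2$, the general results require Lipschitz leading coefficients, including the density [IY, BM, LT], or piecewise smooth coefficients with smooth interfaces [LRR]. For $d=1$, Alessandrini–Escauriaza [AE] proved (2) for bounded measurable coefficients.

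Measurable coefficients in several dimensions are a long-standing question [Z]. For $d\ge3$, some regularity of $a$ is necessary, because Hölder continuous $a$ can have compactly supported eigenfunctions [F].

**Homogenization.** López and Zuazua [LZ] proved for $d=1$ that the cost of null controls stays bounded as $\varepsilon\to0$ for a regular periodic density $\rho(x/\varepsilon)$. For $d\ge2$, the best result we know is that of Tebou [T], who obtains uniform null controllability after adding a second, vanishing control to the equation. The recent work [BT] on homogenization of null controls is also one-dimensional.

**Domains.** For the Laplacian, (2) is known on Lipschitz domains that are locally star-shaped [AEWZ].

### New results

**Theorem A.** *Let $d\ge1$, let $\partial\Omega$ be $C^2$, and let $a$ be Lipschitz. There is $C=C(\Omega,\omega,a,K)$ such that (2) holds with*
$$C_T=\exp\big(C(1+T^{-2})\big)$$
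*for every $T>0$ and every measurable $\rho$ with $0<\rho\le K$.*

**Corollary B (the López–Zuazua problem).** *Let $\Omega$ and $a$ be as in Theorem A. Let $\rho$ be periodic and measurable, with $K^{-1}\le\rho\le K$ and mean $\bar\rho$. Fix $T>0$ and $y_0\in L^2(\Omega)$, and let $f_\varepsilon$ be the null control of minimal $L^2$ norm for the density $\rho(x/\varepsilon)$. Then $\|f_\varepsilon\|_{L^2}\le C\|y_0\|_{L^2}$ uniformly in $\varepsilon$. As $\varepsilon\to0$, $f_\varepsilon$ converges strongly in $L^2$ to the minimal null control for the density $\bar\rho$.*

**Theorem C.** *Let $d=2$, let $\Omega$ be Lipschitz, and let $1<p<\infty$. There are $C,\beta$, depending only on $\Omega,\omega,p,K$, such that (2) holds with $C_T=\exp(C(1+T^{-\beta}))$ whenever*
$$
\|\rho\|_{L^p(\Omega)}\le K,\qquad \|\nabla\sqrt{\det a}\,\|_{L^{2p}(\Omega)}\le K .
$$
*The statement is false for $p=1$, even when $a=I$ and $\Omega$ is a disc.*

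Apart from its determinant, $a$ is only measurable in Theorem C. The Laplace–Beltrami operator of a planar metric $g$ has $\rho=\sqrt{\det g}$ and $a=\rho g^{-1}$, so $\det a=1$. Hence *the heat equation of every bounded, uniformly elliptic, measurable metric on a planar Lipschitz domain is null controllable*. To our knowledge, this is new on general Lipschitz domains even for the Euclidean metric.

**Corollary D (spectral inequality).** *In the setting of Theorem A or C, assume also that $\rho\ge K^{-1}$. If $u$ is a linear combination of eigenfunctions of $A$ with eigenvalues at most $\lambda$, where $\lambda\ge2$, then*
$$
\|u\|_\rho\le\exp(C\lambda^\gamma\log\lambda)\,\|\mathbf 1_\omega u\|_\rho .
$$
*Here $\gamma=2/3$ in the setting of Theorem A, and $\gamma<1$ in that of Theorem C.*

We do not settle the planar case in which $\det a$ is merely measurable. We also do not claim that the exponents above are optimal.

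### Method

Bizama, Hernández-Santamaría, Pérez and Solarte-Ballesteros [BHPS], following [BHL, BH], tie the Carleman parameter $\tau$ to the step of the implicit Euler scheme. They obtain a *relaxed* observability inequality, with an exponentially small remainder. There the step imposes an upper bound on $\tau$, so that the scheme imitates a continuous parabolic Carleman estimate.

We use this idea with the coupling reversed. We take $\tau$ so large that the whole discrete time derivative is absorbed by a *stationary* Carleman estimate. The density is then never differentiated. With time step $h$, the weight costs $e^{Ch^{-\gamma}}$, while $T/h$ steps gain $e^{-T/h}$. If $\gamma<1$, the resulting relaxed inequality implies exact observability for the continuous equation.

For Theorem A, the classical Carleman estimate gives $\gamma=2/3$. For Theorem C we need a three-circles inequality for systems with an $L^p$ potential $V$, with constant $\exp(C\|V\|_p^\gamma)$ and $\gamma<1$, for $p$ arbitrarily close to $1$. The exponent of Davey–Zhu [DZ] is at least $1$ when $p\le2$; see also [MZ]. We prove the required inequality in Section 4.

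## 2. From the Euler scheme to the heat equation

For $h>0$ and $v_0\in L^2_\rho$, put $v_n=(I+hA)^{-n}v_0$. For $n\ge1$ we have $v_n\in H^1_0(\Omega)$ and
$$
\operatorname{div}(a\nabla v_n)=h^{-1}\rho\,(v_n-v_{n-1}). \tag{3}
$$

**Lemma 1.** *Let $0<\gamma<1$. Suppose that for all $h\in(0,1]$, $N\ge1$ and $v_0\in L^2_\rho$,*
$$
\|v_N\|_\rho\le e^{C_0h^{-\gamma}}\Big[\Big(h\sum_{n=1}^N\|v_n\|_{L^2(\omega)}^2\Big)^{1/2}+e^{-N}\|v_0\|_\rho\Big]. \tag{R}
$$
*Then (2) holds with $C_T=\exp(C(1+T^{-\beta}))$, where $\beta=\gamma/(1-\gamma)$ and $C=C(C_0,\gamma,\Omega,K)$.*

*Proof.* Let $u(t)=e^{-tA}v_0$. The energy identity and Poincaré's inequality give
$$\int_0^\infty\|u\|_{L^2(\Omega)}^2\,dt\le C\|v_0\|_\rho^2.$$
By the spectral theorem,
$$
v_n=\int_0^\infty g_n(t)u(t)\,dt,\qquad g_n(t)=\frac{e^{-t/h}(t/h)^{n-1}}{h\,(n-1)!}.
$$
Each $g_n$ is a probability density, and
$$
h\sum_{n=1}^Ng_n(t)=e^{-t/h}\sum_{k<N}\frac{(t/h)^k}{k!}\le\min\big(1,\,2^Ne^{-t/(2h)}\big).
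$$
This is at most $e^{-2N}$ for $t\ge6Nh$. Jensen's inequality therefore gives
$$
h\sum_{n=1}^N\|v_n\|_{L^2(\omega)}^2\le\int_0^{6Nh}\|u\|_{L^2(\omega)}^2\,dt+Ce^{-2N}\|v_0\|_\rho^2 .
$$
Since $e^{-x}\le(1+x)^{-1}$ for $x\ge0$, we also have $\|u(6Nh)\|_\rho\le\|v_N\|_\rho$. Given $s\in(0,1]$, take $h=s/(6N)$ in (R). We obtain
$$
\|u(s)\|_\rho\le e^{C_1(N/s)^\gamma}\big(\|u\|_{L^2((0,s)\times\omega)}+e^{-N}\|u(0)\|_\rho\big). \tag{4}
$$

We remove the remainder by a telescoping series, as in Miller [M]. It suffices to treat $T\le1$. Fix an integer $k\ge2^\beta$ and put $\eta=1/(2k)$. There is $C_2$ such that $C_1(N/s)^\gamma\le\eta N$ whenever $N\ge C_2s^{-\beta}$. Set
$$s_j=2^{-j}T,\qquad N_j=k^{j-1}\lceil C_2s_1^{-\beta}\rceil .$$
Then $N_j\ge C_2s_j^{-\beta}$ and $N_j=2\eta N_{j+1}$ for $j\ge1$. Applying (4) on $(s_j,s_{j-1})$ with $N=N_j$ yields
$$
e^{-2\eta N_j}\|u(s_{j-1})\|_\rho-e^{-2\eta N_{j+1}}\|u(s_j)\|_\rho\le e^{-\eta N_j}\|u\|_{L^2((0,T)\times\omega)} .
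$$
Summing over $j\ge1$ gives (2) with $C_T=Ce^{2\eta N_1}$. ∎

## 3. Bounded densities

We use the stationary case of the global Carleman estimate of [FI]; see [IY] for Lipschitz coefficients. If $\partial\Omega$ is $C^2$ and $a$ is Lipschitz, there are $\varphi\in C^2(\overline\Omega)$ and $C_3,\tau_0>0$, depending only on $\Omega,\omega,a$, such that
$$
\|e^{\tau\varphi}v\|_{L^2(\Omega)}\le C_3\tau^{-3/2}\|e^{\tau\varphi}\operatorname{div}(a\nabla v)\|_{L^2(\Omega)}+C_3\|e^{\tau\varphi}v\|_{L^2(\omega)} \tag{5}
$$
for all $\tau\ge\tau_0$ and $v\in H^2\cap H^1_0(\Omega)$.

*Proof of Theorem A.* We have $\|\rho v_0\|_{L^2}\le\sqrt K\|v_0\|_\rho$. By (3) and elliptic regularity, $v_n\in H^2\cap H^1_0$ for $n\ge1$. Set
$$
\tau=\tau_0+(4C_3K/h)^{2/3},\qquad x_0=\|e^{\tau\varphi}\rho v_0\|_{L^2},\qquad x_n=K\|e^{\tau\varphi}v_n\|_{L^2}\quad(n\ge1).
$$
Equations (3) and (5) give
$$x_n\le\tfrac14(x_n+x_{n-1})+C_3K\|e^{\tau\varphi}v_n\|_{L^2(\omega)}.$$
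Thus $x_n\le\frac13x_{n-1}+2C_3K\|e^{\tau\varphi}v_n\|_{L^2(\omega)}$. Iteration and the Cauchy–Schwarz inequality give
$$
x_N\le3^{-N}x_0+C\Big(\sum_{n=1}^N\|e^{\tau\varphi}v_n\|_{L^2(\omega)}^2\Big)^{1/2}.
$$
Removing the weight costs a factor $e^{2\tau\|\varphi\|_\infty}$, and $\tau\le Ch^{-2/3}$. The factor $h^{-1/2}$ needed to normalize the sum is absorbed into the exponential. So (R) holds with $\gamma=2/3$, and Lemma 1 applies with $\beta=2$. ∎

*Proof of Corollary B.* The uniform bound is Theorem A. For the convergence we use the following fact. If controls $g_\varepsilon$ converge weakly to $g$ in $L^2$, then the corresponding solutions converge in $C([0,T];L^2)$ to the solution with density $\bar\rho$ and control $g$.

Indeed, for $y_0\in H^1_0$ the solutions are bounded in $H^1(0,T;L^2)\cap L^\infty(0,T;H^1_0)$. They are therefore precompact in $C([0,T];L^2)$, and $\rho(\cdot/\varepsilon)\rightharpoonup\bar\rho$ identifies the limit. General $y_0$ follows by density.

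Consequently every weak limit point of $(f_\varepsilon)$ is a null control for $\bar\rho$. Let $\bar f$ be the unique minimal one, with state $\bar y$. It remains to show $\limsup\|f_\varepsilon\|\le\|\bar f\|$.

For $0<\delta<T/2$, the control $\bar f(\cdot+\delta)$ steers $\bar y(\delta)$ to zero in time $T-\delta$. Add a null control for $y_0-\bar y(\delta)$, of norm at most $C\|y_0-\bar y(\delta)\|_{L^2}$. This gives a control $g_\delta$ that steers $y_0$ to zero in time $T-\delta$ for the density $\bar\rho$, with $\limsup_{\delta\to0}\|g_\delta\|\le\|\bar f\|$.

For the density $\rho(x/\varepsilon)$, the control $g_\delta$ leaves a state of size $o(1)$ at time $T-\delta$ as $\varepsilon\to0$. Theorem A removes this state in the remaining time at cost $o(1)$. Hence $\limsup\|f_\varepsilon\|\le\|g_\delta\|$, and we let $\delta\to0$. ∎

## 4. A planar three-circles inequality with sublinear exponent

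Write $D_r=\{|x|<r\}\subset\mathbb R^2$ and $D=D_1$. For $1<p<\infty$ and $\Lambda\ge2$, let $\mathcal S(O,a,p,\Lambda)$ be the class of all $U\in H^1\cap L^\infty(O;\mathbb R^N)$, with $N$ arbitrary, such that $\operatorname{div}(a\nabla U)$ is a function satisfying
$$
|\operatorname{div}(a\nabla U)|\le V|U|\quad\text{for some }V\ge0\text{ with }\|V\|_{L^p(O)}\le\Lambda .
$$
Such $U$ are continuous by De Giorgi's theorem. Vectors carry the Euclidean norm and $N\times N$ matrices carry the operator norm. **No constant below depends on $N$.**

**Proposition 2.** *For each $p\in(1,\infty)$ there is $\gamma<1$ with the following property. Let $0<r_1<r_2<1$, $K^{-1}\le\sigma\le K$ and $\|\nabla\sigma\|_{L^{2p}(D)}\le K$. There are $C$ and $\theta\in(0,1)$, depending only on $p,K,r_1,r_2$, such that every $U\in\mathcal S(D,\sigma I,p,\Lambda)$ satisfies*
$$
\sup_{D_{r_2}}|U|\le e^{C\Lambda^\gamma}\Big(\sup_{D_{r_1}}|U|\Big)^\theta\Big(\sup_D|U|\Big)^{1-\theta}.
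$$

### 4.1. Local bounds

**Lemma 3.** *Let $O'\Subset O$ be discs and $U\in\mathcal S(O,a,p,\Lambda)$. Then, with $C=C(O,O',p,K)$,*
$$
\sup_{O'}|U|\le\Lambda^C\|U\|_{L^2(O)},\qquad\|\nabla U\|_{L^2(O')}\le\Lambda^C\sup_O|U|.
$$

*Proof.* The second bound is Caccioppoli's inequality. For the first, let $\delta(x)=\operatorname{dist}(x,\partial O)$ and $S=\sup_O\delta|U|$. If $0<\vartheta\le\frac12$, then $|U|\le2S/\delta(x)$ on the disc of centre $x$ and radius $\vartheta\delta(x)$. Apply the scalar local boundedness estimate [GT, Theorem 8.17] on this disc to $U\cdot\xi$, for each unit vector $\xi$. It gives
$$S\le C\vartheta^{-1}\|U\|_{L^2(O)}+C\vartheta^{2-2/p}\Lambda S.$$
Choose $\vartheta$ to be a negative power of $\Lambda$ that makes the last term at most $S/2$. ∎

### 4.2. The weight

To absorb a singular potential we need a weight with a large Laplacian where the potential is large. This can create regions where the gradient of the weight is small, and the Carleman estimate is weak there. The next lemma adds more Laplacian in those regions and shows that the total amount added is small.

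**Lemma 4.** *There is an absolute constant $\alpha\in(0,\frac12]$ with the following property. Let $1<q<2$, $0<r_0<1$ and $\mathcal A=\{r_0<|x|<1\}$. Let $\tau\ge\tau_1(q,r_0)$ and $t\ge4\tau$, and let $\mu\ge0$ vanish outside $D$, with $\|\mu\|_q\le\tau$. Then there is $\psi\in W^{2,q}(D)$ with*
$$\|\psi\|_{L^\infty(D)}\le C(q,r_0)\,\tau\log\tau$$
*such that $\Phi=-t\log|x|+\psi$ satisfies*
$$
\Delta\Phi\ge\mu,\qquad\Delta\Phi+|\nabla\Phi|^2\ge\tau^{1+\alpha}\qquad\text{a.e. in }\mathcal A. \tag{6}
$$

*Proof.* Let $M=\tau^{1+\alpha}$ and $\mathcal Ng=\frac1{2\pi}\log|\cdot|*g$. On the closed convex set $\{0\le\nu\le M\mathbf 1_{\mathcal A}\}\subset L^2$, consider the map
$$
\nu\mapsto\mathbf 1_{\mathcal A}\big(M-|\nabla\Phi_\nu|^2\big)_+,\qquad\Phi_\nu=-t\log|x|+\mathcal N(\mu+\nu).
$$
The operator $\nabla\mathcal N$ is compact on $L^2(\mathcal A)$, and $\xi\mapsto(M-|\xi|^2)_+$ is Lipschitz. Schauder's theorem gives a fixed point $\nu$. Set $\psi=\mathcal N(\mu+\nu)$ and $\Phi=\Phi_\nu$. Then $\Delta\Phi=\mu+\nu$ away from the origin, and (6) holds.

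We claim that $Q:=\int\nu\le C\tau$. We may assume $Q\ge\tau$. Then
$$
\|\nabla\psi\|_{L^1(D_2)}+\|\nabla^2\mathcal N\mu\|_{L^1(D_2)}\le CQ. \tag{7}
$$
For $1<r\le2$, the Calderón–Zygmund inequality gives $\|\nabla^2\mathcal N\nu\|_r\le c(r-1)^{-1}\|\nu\|_r$, with $c$ absolute. Take $r-1=(1+\alpha\log\tau)^{-1}$. Since
$$\|\nu\|_r\le Q(M/Q)^{1-1/r}\le Q\tau^{\alpha(r-1)}\le eQ,$$
we get
$$
\|\nabla^2\mathcal N\nu\|_{L^1(D_2)}\le c_*Q(1+\alpha\log\tau), \tag{8}
$$
where $c_*$ is absolute and independent of $\alpha$.

Since $\sqrt M\le\tau^{3/4}$, there is a smooth $\eta:[0,\infty)\to[0,1]$ with
$$\eta=1\text{ on }[0,\sqrt M],\qquad\eta=0\text{ on }[\tau,\infty),\qquad|\xi\eta'(\xi)|\le5/\log\tau .$$
Fix $\zeta\in C_c^\infty(D_2\setminus\{0\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\mathcal A$. The field $X=\eta(|\nabla\Phi|)\nabla\Phi$ satisfies $|X|\le\tau$. Away from the origin,
$$
\operatorname{div}X\ge\eta(|\nabla\Phi|)\Delta\Phi-\frac5{\log\tau}|\nabla^2\Phi|\,\mathbf 1_{\{|\nabla\Phi|\le\tau\}} .
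$$
On $\{\nu>0\}$ we have $|\nabla\Phi|<\sqrt M$, so $\eta(|\nabla\Phi|)\Delta\Phi\ge\nu$. Integrating against $\zeta$ gives
$$
Q\le C\tau+\frac5{\log\tau}\int_E|\nabla^2\Phi|,\qquad E=\operatorname{supp}\zeta\cap\{|\nabla\Phi|\le\tau\}.
$$
On $E$ we have $|\nabla\psi|\ge t/2-\tau\ge t/4$. Hence $|\nabla^2(t\log|x|)|\le Ct\le C|\nabla\psi|$ on $E$. By (7) and (8),
$$
Q\le C\tau+\frac{CQ}{\log\tau}+5c_*\alpha Q .
$$
Take $\alpha=\min(\frac12,\frac1{20c_*})$ and $\tau_1$ large. The claim follows.

Finally, $\|\mathcal N\mu\|_{L^\infty(D)}\le C\tau$ by Hölder's inequality. Splitting the convolution at distance $1/M$ gives $\|\mathcal N\nu\|_{L^\infty(D)}\le C(1+Q)\log M$. ∎

### 4.3. Proof of Proposition 2

Extend $\sigma$ to the torus $\mathbb T=(\mathbb R/4\mathbb Z)^2\supset D$, keeping $K^{-1}\le\sigma\le K$ and $\|\nabla\sigma\|_{2p}\le C$. Put
$$L=\sigma^{-1}\operatorname{div}(\sigma\nabla\cdot)=\Delta+b\cdot\nabla,\qquad\|b\|_{2p}\le C.$$
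After multiplying $V$ and $\Lambda$ by $K$, we have $|LU|\le V|U|$ in $D$. Extend $V$ by zero. We may assume that $\Lambda$ is large.

Let $q=2p/(p+1)$, so that $1<q<\min(2,p)$. Define
$$
\gamma_0=\frac{p+1}{p+1+\alpha(p-1)/2}<1,\qquad\kappa=\Lambda^{\gamma_0},\qquad m=\kappa^{1+\alpha/2},\qquad\tau=\kappa\log^4\kappa .
$$
The large part $V_2=V\mathbf 1_{\{V>m\}}$ of the potential satisfies
$$\|V_2\|_q\le\Lambda^{p/q}m^{1-p/q}=\kappa.$$
We prove the proposition for any $\gamma\in(\gamma_0,1)$.

**Step 1: an interpolation inequality.** Let $w\in H^1\cap L^\infty(\mathbb T)$ be scalar or matrix valued, with $Lw\in L^q$. Since $1/q=1/(2p)+1/2$, we have $\Delta w\in L^q$, so $w\in W^{2,q}$. We claim that
$$
\|\nabla w\|_{2q}^2\le C\|w\|_\infty\big(\|Lw\|_q+\|w\|_\infty\big). \tag{9}
$$
View $w$ as a periodic function on $\mathbb R^2$, and let $\mathcal M$ be the Hardy–Littlewood maximal operator. Green's formula on a disc of radius $r$ gives, a.e.,
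$$|\nabla w|\le C\big(r^{-1}\|w\|_\infty+r\,\mathcal M|\Delta w|\big).$$
For matrices, apply the scalar bound to $\xi\cdot w\xi'$ with unit vectors $\xi,\xi'$. Optimizing in $r$ and using the maximal theorem, we get
$$\|\nabla w\|_{2q}^2\le C\|w\|_\infty\|\Delta w\|_q\le C\|w\|_\infty\big(\|Lw\|_q+\|b\|_{2q}\|\nabla w\|_{2q}\big).$$
This implies (9).

**Step 2: a regular substitute for $V_2$.** We solve
$$
-L\ell+e^\ell=g:=\kappa+(\log\kappa)^2V_2\qquad\text{on }\mathbb T. \tag{10}
$$
Note that $\|g\|_q\le C\kappa\log^2\kappa\le\kappa^2$. The constant $\log\kappa$ is a subsolution.

For a supersolution, let $q'=q/(q-1)$, $\lambda=\kappa^{2q'}$ and $z=(\lambda-L)^{-1}g\ge0$. Nash's bound $\|e^{tL}\|_{L^q\to L^\infty}\le C(1+t^{-1/q})$ gives $z\le C\lambda^{-1/q'}\|g\|_q\le C$. Since $e^z\ge z$, the function $\log\lambda+z$ is a supersolution. Hence (10) has a solution $\ell\in H^1$ with
$$\log\kappa\le\ell\le C\log\kappa .$$

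Put $s=e^\ell$, a bounded function with $s\ge\kappa$. Testing (10) with $\sigma s^{q-1}$ gives $\|s\|_q\le C\|g\|_q$. Together with (9), this yields
$$
\|s\|_q\le C\kappa\log^2\kappa,\qquad\|\nabla\ell\|_{2q}^2\le C\kappa\log^3\kappa. \tag{11}
$$
The operator $G=(s-L)^{-1}$ preserves positivity. Since $\ell\ge1$, we have $(s-L)\ell=g+s(\ell-1)\ge g$. Therefore
$$
GV_2\le\ell/\log^2\kappa\le\tfrac14. \tag{12}
$$

**Step 3: removing $V_2$.** We use a matrix version of the positive multipliers of [KSW, LMNN]. Write $LU=PU$, where $P=(LU)U^{\mathsf T}/|U|^2$, and set $P=0$ where $U=0$ and outside $D$. Then $|P|\le V$. Split $P=P_1+P_2$ with $P_2=P\mathbf 1_{\{V>m\}}$, so that $|P_1|\le m$ and $|P_2|\le V_2$.

Positivity of $G$ gives $|GF|\le G|F|$ for matrix functions $F$. By (12), the map $W\mapsto I-G(P_2W)$ is a contraction of $L^\infty$ with constant $\frac14$. Its fixed point satisfies
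$$
|W-I|\le\tfrac13,\qquad LW=P_2W+s(W-I).
$$
By (9) and (11), the function $B=3|\nabla W|+|b|$ satisfies
$$
\|B\|_{2q}^2\le C\kappa\log^2\kappa. \tag{13}
$$

Let $Z=W^{-1}U$, so that $|Z|$ and $|U|$ are comparable. Both $U$ and $W$ lie in $W^{2,q}_{\rm loc}(D)$, which is an algebra, and so does $Z$. The product rule gives
$$W\,LZ=P_1WZ-s(W-I)Z-2\sum_j\partial_jW\,\partial_jZ.$$
Consequently
$$
|\Delta Z|\le3\max(m,s)|Z|+B|\nabla Z|. \tag{14}
$$
Here $s$ and $Z$ are bounded, and $B\in L^{2q}$ with $2q>2$. The usual elliptic bootstrap gives $Z\in W^{2,2q}_{\rm loc}(D)\subset C^1(D)$.

**Step 4: the Carleman estimate.** Let
$$\mu=\big(108s+3B^2+|\nabla\ell|^2\big)\mathbf 1_D.$$
By (11) and (13), $\|\mu\|_q\le\tau$. For $t\ge4\tau$, take $\Phi$ from Lemma 4 with $r_0=r_1/4$, and write $d\pi=e^{2\Phi}dx$.

We use two classical inequalities for real functions $w$ with compact support in $\mathcal A$:
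$$
2\int\Delta\Phi\,|\nabla w|^2d\pi\le\int|\Delta w|^2d\pi\qquad(w\in H^2\cap C^1), \tag{15}
$$
$$
\int\big(\Delta\Phi+|\nabla\Phi|^2\big)|w|^2d\pi\le\int|\nabla w|^2d\pi\qquad(w\in H^1\cap L^\infty). \tag{16}
$$
Inequality (15) follows by taking $F=\partial w$ in the Carleman–Hörmander identity
$$\int|\bar\partial F|^2d\pi=\int|\partial F+2F\partial\Phi|^2d\pi+\frac12\int\Delta\Phi\,|F|^2d\pi.$$
For (16), put $v=e^\Phi w$, expand $\int|\nabla v-v\nabla\Phi|^2dx$, and integrate the cross term by parts. Both inequalities pass from smooth $\Phi$ to $\Phi\in W^{2,q}$ by approximation, since $W^{2,q}\subset C^0\cap H^1$. They extend to vectors by summing over components.

Fix $r_2<r_3<r_4<r_5<1$. Let $\chi$ be a smooth cutoff supported in $\{r_1/3\le|x|\le r_5\}$, with $0\le\chi\le1$ and $\chi=1$ on $\{r_1/2\le|x|\le r_4\}$. Put $w=\chi Z$.

Apply (16) to $\sqrt s\,w$. We have
$$|\nabla(\sqrt s\,w)|^2\le2s|\nabla w|^2+\tfrac12|\nabla\ell|^2s|w|^2,$$
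and the last term can be absorbed because $\Delta\Phi\ge|\nabla\ell|^2$. Moreover, (6) and $s\ge\kappa$ give $s(\Delta\Phi+|\nabla\Phi|^2)\ge\max(m,s)^2$. Hence
$$
\int\max(m,s)^2|w|^2d\pi\le4\int s|\nabla w|^2d\pi. \tag{17}
$$

By (14),
$$|\Delta w|\le3\max(m,s)|w|+B|\nabla w|+R,\qquad R=C\big((1+B)|U|+|\nabla U|\big)\mathbf 1_{\operatorname{supp}\nabla\chi}.$$
Now (15) and (17) give
$$
2\int\Delta\Phi\,|\nabla w|^2d\pi\le\int(108s+3B^2)|\nabla w|^2d\pi+3\int R^2d\pi .
$$
Since $\Delta\Phi\ge108s+3B^2$, the first term on the right is absorbed. Using (17) again, we conclude that
$$
\int|w|^2d\pi\le\int R^2d\pi. \tag{18}
$$

**Step 5: conclusion.** Let $S_1=\sup_{D_{r_1}}|U|$ and $S=\sup_D|U|$. By Lemma 3 and (13), the $L^2$ norm of $R$ is at most $\Lambda^CS_1$ on the inner part of its support and at most $\Lambda^CS$ on the outer part. Also $\|\psi\|_\infty\le C\tau\log\tau\le C\Lambda^\gamma$. Thus (18) gives
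$$
\|U\|_{L^2(D_{r_3})}\le e^{C\Lambda^\gamma}\Big[(3r_3/r_1)^tS_1+(r_3/r_4)^tS\Big]\qquad(t\ge4\tau).
$$
After increasing $C$, this also holds for $0\le t<4\tau$, because then $(r_3/r_4)^t\ge e^{-C\tau}$.

Choose $t\ge0$ with $(3r_4/r_1)^t=S/S_1$, or let $t\to\infty$ if $S_1=0$. The bracket becomes $2S_1^\theta S^{1-\theta}$, where $\theta=\log(r_4/r_3)/\log(3r_4/r_1)$. Lemma 3 converts the $L^2(D_{r_3})$ bound into the required bound on $D_{r_2}$. ∎

## 5. Proof of Theorem C

### 5.1. Measurable conformal structures

**Lemma 5.** *Suppose $\sigma=\sqrt{\det a}$ satisfies $\|\nabla\sigma\|_{L^{2p}(D)}\le K$, and let $O\subset D_{1/2}$ be a disc. There are $C$ and $\gamma,\theta\in(0,1)$, depending only on $p,K,O$, such that every $U\in\mathcal S(D,a,p,\Lambda)$ satisfies*
$$
\sup_{D_{1/2}}|U|\le e^{C\Lambda^\gamma}\Big(\sup_O|U|\Big)^\theta\Big(\sup_D|U|\Big)^{1-\theta}.
$$

*Proof.* We use three standard facts about quasiconformal maps [AIM].

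1. By the measurable Riemann mapping theorem, there is a $K$-quasiconformal homeomorphism $F:D\to D$ that sends the centre of $O$ to $0$ and satisfies $DF\,a\,DF^{\mathsf T}=\sigma J_FI$. Composition with $F^{\pm1}$ preserves $H^1\cap L^\infty$.
2. By Mori's theorem, $F$ and $F^{-1}$ are Hölder continuous on $\overline D$, with constants depending only on $K$. Hence $D_{r_1}\subset F(O)$ and $F(D_{1/2})\subset D_{r_2}$ for some $0<r_1<r_2<1$ depending only on $K$ and $O$.
3. By Bojarski's higher integrability theorem, applied after reflection in the unit circle, $\int_DJ_F^{-\delta}=\int_DJ_{F^{-1}}^{1+\delta}\le C(K)$ for some $\delta=\delta(K)>0$.

For $g\ge0$, put $g^\sharp=(g\circ F^{-1})J_{F^{-1}}$. Define $r\in(1,p)$ by $(r-1)p/(p-r)=\delta$. Hölder's inequality gives
$$
\int_D(g^\sharp)^r=\int_Dg^rJ_F^{1-r}\le C\|g\|_p^r .
$$
The functions $\tilde U=U\circ F^{-1}$ and $\tilde\sigma=\sigma\circ F^{-1}$ satisfy
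$$
|\operatorname{div}(\tilde\sigma\nabla\tilde U)|\le V^\sharp|\tilde U|,\qquad|\nabla\tilde\sigma|^2\le K\big(|\nabla\sigma|^2\big)^\sharp .
$$
So Proposition 2 applies to $\tilde U$, with $r$ in place of $p$. ∎

### 5.2. The relaxed inequality

Let $h\in(0,1]$ and $q=2p/(p+1)$. Hölder's inequality gives $\|\rho v\|_q\le\sqrt K\|v\|_\rho$. Since $q>1$, equation (3) and the global boundedness estimate [GT, Theorem 8.16] give
$$
\|v_n\|_\infty\le Ch^{-1}\|v_0\|_\rho\qquad(n\ge1). \tag{19}
$$
Collect the time levels into one vector, whose first component is constant:
$$
U=\big(e\|v_1\|_\infty,\ e^2v_2,\ \dots,\ e^Nv_N\big).
$$
By (3), $|\operatorname{div}(a\nabla U)|\le(1+e)h^{-1}\rho|U|$. Thus $U\in\mathcal S(\Omega,a,p,4K/h)$. Put $S=\sup_\Omega|U|$.

Choose finitely many bi-Lipschitz charts $\Theta_i:D\to\mathbb R^2$ such that the sets $\Theta_i(D_{1/2})$ cover $\overline\Omega$. We require that $\Theta_i^{-1}(\Omega)$ be either $D$ or the upper half-disc. In two dimensions, the pulled-back matrix has determinant $(\det a)\circ\Theta_i$.

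In a boundary chart, extend the components coming from $H^1_0(\Omega)$ by odd reflection, and keep the first component constant. Extend the matrix by $a(Jx)=Ja(x)J$, where $J=\operatorname{diag}(1,-1)$. Then $|U|$ and $\det a$ are even, and the differential inequality holds in all of $D$ with the evenly extended potential.

Lemma 5 therefore applies in every chart, with a larger $K$. Let $O_i=\Theta_i(D_{1/2})\cap\Omega$. For each fixed nonempty open $O'\subset O_i$ we obtain
$$
\sup_{O_i}|U|\le e^{Ch^{-\gamma}}\Big(\sup_{O'}|U|\Big)^\theta S^{1-\theta},\qquad\gamma<1.
$$

Fix a disc $O_*\Subset\omega$. Since $\Omega$ is connected, each $O_i$ is joined to $O_*$ by a finite chain of overlapping sets $O_j$. Iterating along these chains gives
$$S\le e^{Ch^{-\gamma}}\Big(\sup_{O_*}|U|\Big)^{\theta'}S^{1-\theta'}$$
for some $\theta'>0$ and $\gamma<1$. By Lemma 3, it follows that $S\le e^{Ch^{-\gamma}}\|U\|_{L^2(\omega)}$. In particular,
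$$
e^N\|v_N\|_\infty\le e^{Ch^{-\gamma}}\Big[\|v_1\|_\infty+e^N\Big(\sum_{n=1}^N\|v_n\|_{L^2(\omega)}^2\Big)^{1/2}\Big].
$$
Together with (19) and $\|v_N\|_\rho\le C\|v_N\|_\infty$, this is (R). All constants depend only on $\Omega,\omega,p,K$. Lemma 1 gives the positive part of Theorem C.

### 5.3. Failure for $p=1$

Take $\Omega=D$, $a=I$ and
$$\rho(x)=|x|^{-2}\big(\log(e/|x|)\big)^{-3/2}.$$
Then $\rho\ge1$ and $\rho\in L^1(D)$. The form domain of $A$ is $H^1_0\cap L^2_\rho$. The function $u_0=\min\big(1,n^{-1}\log(1/|x|)\big)$ satisfies
$$\|\nabla u_0\|_2^2=2\pi/n,\qquad\|u_0\|_\rho^2\ge4\pi(n+1)^{-1/2}.$$
The Dirichlet energy of $u(t)=e^{-tA}u_0$ is nonincreasing. Poincaré's inequality and the energy identity therefore give
$$
\|u\|_{L^2((0,T)\times\omega)}^2\le\frac{CT}n,\qquad\|u(T)\|_\rho^2\ge\frac{4\pi}{\sqrt{n+1}}-\frac{4\pi T}n .
$$
Letting $n\to\infty$ shows that (2) fails for every $T$ and $\omega$. ∎

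## 6. Proof of Corollary D

Fix a ball $\omega'\Subset\omega$. Apply (R) on $\omega'$ with $h=1/\lambda$ and $v_0=(I+hA)^Nu$. Then $v_N=u$ and $\|v_0\|_\rho\le2^N\|u\|_\rho$. For $N=\lceil C_4\lambda^\gamma\rceil$ with $C_4$ large, the remainder is absorbed. Expanding $v_n=(I+hA)^{N-n}u$ gives
$$
\|u\|_\rho\le e^{CN}\max_{0\le k<N}\|(hA)^ku\|_{L^2(\omega')}, \tag{20}
$$
with $C$ independent of $C_4$.

Consider the $L^2(\omega')$-valued function $F(s)=\cos(s\sqrt{hA})u\big|_{\omega'}$. The wave equation associated with $A$ has propagation speed at most $K$. Hence there is $c\in(0,1]$, independent of $\lambda$, such that
$$\|F(s)\|\le\sqrt K\,\|\mathbf 1_\omega u\|_\rho\qquad(|s|\le c).$$
All derivatives of $F$ are bounded by $\sqrt K\|u\|_\rho$. So its Taylor polynomial of degree $5N-1$ at $0$ differs from $F$ by at most $\sqrt K\|u\|_\rho/(5N)!$ on $[-c,c]$.

On $\omega'$ we have $F^{(2k)}(0)=(-hA)^ku$. Apply Markov's inequality $2k$ times to the Taylor polynomial, and insert the result in (20):
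$$
\|u\|_\rho\le e^{CN}N^{4N}\Big(\|\mathbf 1_\omega u\|_\rho+\frac{\|u\|_\rho}{(5N)!}\Big).
$$
Since $(5N)!\ge N^{5N}$, the last term is absorbed when $C_4$ is large. ∎

## References

[AE] G. Alessandrini, L. Escauriaza, *Null-controllability of one-dimensional parabolic equations*, ESAIM Control Optim. Calc. Var. 14 (2008).

[AEWZ] J. Apraiz, L. Escauriaza, G. Wang, C. Zhang, *Observability inequalities and measurable sets*, J. Eur. Math. Soc. 16 (2014).

[AIM] K. Astala, T. Iwaniec, G. Martin, *Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane*, Princeton University Press, 2009.

[BH] F. Boyer, V. Hernández-Santamaría, *Carleman estimates for time-discrete parabolic equations and applications to controllability*, ESAIM Control Optim. Calc. Var. 26 (2020).

[BHL] F. Boyer, F. Hubert, J. Le Rousseau, *Discrete Carleman estimates for elliptic operators and uniform controllability of semi-discretized parabolic equations*, J. Math. Pures Appl. 93 (2010).

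[BHPS] P. Bizama, V. Hernández-Santamaría, A. A. Pérez, J. Solarte-Ballesteros, *Carleman estimates and φ-null controllability for a fully discrete fourth-order parabolic equation*, arXiv preprint, November 2026.

[BM] N. Burq, I. Moyano, *Propagation of smallness and control for heat equations*, J. Eur. Math. Soc. 25 (2023).

[BT] J. A. Bárcena-Petisco, M. Tucsnak, *On the homogenization of norm and time optimal controls for parabolic equations with oscillating coefficients*, arXiv:2609.14622.

[DZ] B. Davey, J. Zhu, *Quantitative uniqueness of solutions to second order elliptic equations with singular potentials in two dimensions*, arXiv:1704.00632.

[F] N. Filonov, *Second-order elliptic equation of divergence form having a compactly supported solution*, J. Math. Sci. 106 (2001).

[FI] A. V. Fursikov, O. Yu. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.

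[GT] D. Gilbarg, N. Trudinger, *Elliptic Partial Differential Equations of Second Order*, 2nd ed., Springer, 1983.

[IY] O. Yu. Imanuvilov, M. Yamamoto, *Carleman inequalities for parabolic equations in Sobolev spaces of negative order and exact controllability for semilinear parabolic equations*, Publ. RIMS 39 (2003).

[KSW] C. Kenig, L. Silvestre, J.-N. Wang, *On Landis' conjecture in the plane*, Comm. Partial Differential Equations 40 (2015).

[LMNN] A. Logunov, E. Malinnikova, N. Nadirashvili, F. Nazarov, *The Landis conjecture on exponential decay*, arXiv:2007.07034.

[LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. Partial Differential Equations 20 (1995).

[LRR] J. Le Rousseau, L. Robbiano, *Local and global Carleman estimates for parabolic operators with coefficients with jumps at interfaces*, Invent. Math. 183 (2011).

[LT] K. Le Balc'h, L. Thabouti, *Elliptic $L^p$ Carleman estimates near the boundary, quantitative unique continuation, and applications to controllability and stabilization*, arXiv:2611.11410.

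[LZ] A. López, E. Zuazua, *Uniform null-controllability for the one-dimensional heat equation with rapidly oscillating periodic density*, Ann. Inst. H. Poincaré Anal. Non Linéaire 19 (2002).

[M] L. Miller, *A direct Lebeau–Robbiano strategy for the observability of heat-like semigroups*, Discrete Contin. Dyn. Syst. Ser. B 14 (2010).

[MZ] E. Malinnikova, J. Zhu, *Doubling inequalities and propagation of smallness for Schrödinger equations with singular potentials*, arXiv:2609.12192.

[T] L. Tebou, *Uniform null controllability of the heat equation with rapidly oscillating periodic density*, C. R. Math. Acad. Sci. Paris 347 (2009), 779–784.

[Z] E. Zuazua, *Controllability and observability of partial differential equations: some results and open problems*, Handbook of Differential Equations: Evolutionary Equations, vol. 3, Elsevier, 2007.
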